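\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Displacement of fibers of monotone toric manifolds]
{Displacement of Lagrangian fibers of monotone toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fukaya, Oh, Ohta and Ono showed that in a monotone compact toric manifold only the central fiber of the moment map has nonzero Floer cohomology. We prove, in every dimension, that all the other fibers are displaceable and that their displacement energy equals the Floer theoretic lower bound. This answers a question of Entov and Polterovich: the central fiber is always a stem. The proof does not use Ewald's conjecture, and it applies to fibers which are known to be inaccessible to probes. In complex dimension at least four we also classify, up to Hamiltonian isotopy, the fibers outside a countable union of rays.
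\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Lagrangian submanifold with nonzero Floer cohomology cannot be displaced from itself by a Hamiltonian diffeomorphism. For the torus fibers of compact toric manifolds this cohomology was calculated by Cho and Oh \cite{CO} and by Fukaya, Oh, Ohta and Ono \cite{FOOO1,FOOO2}. Remarks 5.8 and 5.12 of \cite{FOOO1} raise the converse problem. Is a fiber displaceable when Floer theory allows it to be, and does Floer theory compute its displacement energy?

The basic case is that of a monotone toric manifold, in which exactly one fiber has nonzero Floer cohomology \cite[Theorem 7.11]{FOOO1}. Entov and Polterovich \cite{EP} asked whether this fiber is a \emph{stem}, that is, whether all the other fibers are displaceable. McDuff \cite{Mc1} introduced probes to study this question and answered it in complex dimension at most three. She showed that probes suffice exactly when the moment polytope satisfies the star Ewald condition, a strong form of a conjecture of Ewald \cite{Ew} on lattice points. Conditions of this type have since been verified for special classes of polytopes \cite{CPS,Tu}. However, a computer search by Paffenholz shows that the star Ewald condition, which holds up to dimension five, fails in dimension six (see \cite{Mc1,Mc2}). McDuff pointed out in \cite{Mc2} that the corresponding fibers might be nondisplaceable in spite of their vanishing Floer cohomology.

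Our results for monotone toric manifolds are the following.
\begin{enumerate}
\item Every noncentral fiber is displaceable, and its displacement energy is the one predicted by Floer theory.
\item In complex dimension at least four, we determine which fibers are Hamiltonian isotopic to a given fiber outside a countable union of rays.
\end{enumerate}

We now state them precisely. Let $(X,\omega)$ be a compact toric manifold of complex dimension $n$ with $[\omega]=c_1(X)$. Let $N$ be the lattice of the torus and $M$ its dual. We write $y(b)$ for the pairing of $y\in M_\R$ and $b\in N$. We normalize the moment map $\pi:X\to M_\R$ so that its image is
$$
P=\{y\mid \ell_i(y)\ge0\text{ for all }i\},\qquad \ell_i(y)=1+y(v_i),
$$
where the $v_i$ are the primitive inward normals of the facets. (Our circles have length $1$, so the factor $2\pi$ of \cite{FOOO1} does not appear.) We put
$$
L(u)=\pi^{-1}(u),\qquad h(u)=\min_i\ell_i(u),\qquad B(u)=\{v_i\mid \ell_i(u)=h(u)\}.
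$$
We denote the displacement energy by $e$.

\begin{thm}\label{main}
For every $u\in\Int P\setminus\{0\}$ the fiber $L(u)$ is displaceable, and
$$
e(L(u))=h(u).
$$
In particular $L(0)$ is a stem.
\end{thm}

Theorem 5.11 of \cite{FOOO1} states that $e(L(u))\ge\overline{\mathfrak E}(u)$, where $\overline{\mathfrak E}(u)$ is a threshold defined by the potential function. All terms of that function have valuation at least $h(u)$, so $\overline{\mathfrak E}(u)\ge h(u)$. Thus the content of Theorem \ref{main} is the upper bound. Since $L(0)$ has nonzero Floer cohomology, we obtain:

\begin{cor}
A fiber of a monotone compact toric manifold is nondisplaceable if and only if it is balanced in the sense of \cite{FOOO1}. The equality $e(L(u))=\overline{\mathfrak E}(u)$ holds for all $u\in\Int P$.
\end{cor}

Let $\nu$ be the greatest common divisor of the lattice lengths of the edges of $P$. All vertices $w$ of $P$ are congruent modulo $\nu M$, and we put
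$$
G=\{g\in GL(M)\mid gw\equiv w \bmod \nu M\}.
$$
We write $g^*$ for the transpose of $g$. We call $y\in M_\R$ \emph{rational} if it is a real multiple of a lattice vector, and \emph{irrational} otherwise.

\begin{thm}\label{classify}
Let $n\ge4$ and $u,u'\in\Int P$, with $u$ irrational. Then $L(u)$ is Hamiltonian isotopic to $L(u')$ if and only if there exists $g\in G$ with $gu=u'$ and $g^*B(u')=B(u)$.
\end{thm}

For $n\ge4$ we prove both theorems by embedding a coisotropic $S^2\times T^{n-1}$ in $X$, so that $L(u)$ lies over a circle of area $h(u)$ in a sphere of area greater than $2h(u)$. A probe lies over one straight segment of $P$. Our submanifold lies near a large finite graph, which is built by induction on $h$. The inductive step lowers $h$ by a fixed amount. It uses only directions with coordinates $0,\pm1$ at a \emph{single} vertex of $P$, whereas the star Ewald condition asks for this at all vertices at once.

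\begin{rem}
The local operations which we use come from earlier work. Deflecting a probe by a symmetric probe is due to Abreu, Borman and McDuff \cite{ABM}. The Euclidean algorithm for product tori is due to Chekanov \cite{Ch}, and was expressed through symmetric probes by Brendel \cite{Br2}. Necessary conditions of the kind in Theorem \ref{classify} also appear in \cite{Ch,Br2}. Our bending operation is a form of the nodal slide \cite{Sy} and of the construction of twist tori \cite{CS}. In complex dimension two, Schmitz \cite{Sc} used nodal slides to lengthen probes. The new points here are the induction, which lets these operations be nested to any depth without self-intersections, and the treatment of rational $u$.
\end{rem}

\begin{rem}
We make no claim about toric manifolds which are not monotone, and we do not classify the rational fibers.
\end{rem}

The paper is organized as follows. Section \ref{sec:frames} fixes notation. Section \ref{sec:routes} reduces the construction of coisotropic submanifolds to that of certain graphs in $P$, which we call routes. In Section \ref{sec:exist} we state three existence results for routes, and in Section \ref{sec:main} we deduce Theorems \ref{main} and \ref{classify} from them. Their proofs are postponed to Sections \ref{sec:wall}--\ref{sec:higher}. The appendix contains a local model.

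\section{Monotone toric manifolds}\label{sec:frames}

We assume $n\ge4$ unless we say otherwise. At a vertex $w$ of $P$ we denote by $\e_i$ the primitive edge vectors. They form the basis dual to the normals $v_i$ at $w$.

We call $h(y)$ the \emph{height} of $y\in P\setminus\{0\}$ and $\#B(y)$ its \emph{level}. The point $y/(1-h(y))$ lies on $\partial P$, and $B(y)$ is the set of normals of the facets through it. In particular $B(y)$ is part of a basis of $N$. We put
$$
N_0=\{\gamma\in N\mid w(\gamma)\equiv0\bmod\nu\},\qquad
N_1=\{b\in N\mid w(b)\equiv-1\bmod\nu\}.
$$
These sets do not depend on the vertex $w$, and $N_1$ contains every $v_i$.

\begin{defn}
A \emph{marked point} is a pair $(y,B)$, where $B\subset N_1$ is a nonempty part of a basis of $N$ and $y\in M_\R$ takes a constant value $-r\in[-1,0)$ on $B$. Its height is $1-r$. The \emph{gap} of $b\in N_1$ is $y(b)+r$. A \emph{frame} is a basis of $N$ which contains $B$ and lies in $N_1$. A \emph{placement} is an element $g\in G$ with $g^*B(gy)=B$.
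\end{defn}

Frames exist: complete $B$ to a basis, and add multiples of an element of $B$ to the new vectors. A bijection between a frame and the normals at a vertex $w$ determines $g\in G$ such that $g^*$ sends each normal to the corresponding vector of the frame. We say that $g$ \emph{puts the frame at $w$}. If the gaps of the frame outside $B$ are positive and small, then $g$ is a placement and $gy$ is close to $rw$.

\begin{lem}\label{frames}
Let $(y,B)$ be a marked point with $\#B=q$.
\begin{enumerate}
\item If $y$ is irrational and $q\le n-2$, there are frames whose gaps outside $B$ are positive and arbitrarily small. If they are put at a given vertex, with $B$ on given normals, the resulting points $gy$ do not lie on finitely many lines.
\item If $y$ is rational or $q=n-1$, there is a frame with gaps $(0,\dots,0,rc)$, where $0\le c\le\nu/2$.
\end{enumerate}
\end{lem}

\begin{proof}
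Let $B=\{b_1,\dots,b_q\}$, and write the other vectors of a frame as $b_1+\gamma_l$. Their gaps are $y(\gamma_l)$. We may apply $GL_{n-q}(\Z)$ to the $\gamma_l$. We may also add $\pm\nu b_1$ to one of them, which changes its gap by $\mp\nu r$. Now (2) follows from the Euclidean algorithm.

In case (1) we can make two gaps independent over $\Q$. Indeed, if all gaps are commensurable, we make one of them zero and then replace it by $\nu r$. The Euclidean algorithm makes these two gaps positive and small. If $\alpha$ is one of them, we can add any multiple of $\alpha$ to each of the other gaps. This makes all gaps small and positive. It also gives a progression of step $\alpha$ on a line on which one gap equals $\alpha$. Letting $\alpha\to0$ proves the last assertion.
\end{proof}

A \emph{graph} will mean a finite union of closed segments in $M_\R$. We use the last assertion of (1) in the following way. Given a graph $Z$ and finitely many directions which do not vanish on a normal carrying $B$, we can choose $gy$ so that the lines through it in these directions miss $Z$.

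For $0\ne\xi\in M$ we call the line $y+\R\xi$ \emph{irrational} if all its points are irrational. Equivalently, $y$ takes two $\Q$-independent values on $\xi^\perp\cap N$. Equivalently again, the line lies in no $2$-dimensional subspace defined over $\Q$. We note two consequences.
\begin{itemize}
\item If $y$ is irrational, the $\xi$ for which $y+\R\xi$ is not irrational lie in one $2$-dimensional subspace containing $y$.
\item If $y$ runs along an irrational line and $\xi$ is fixed, then $y+\R\xi$ is irrational for all but countably many $y$.
\end{itemize}

\section{Deflection and bending of probes}\label{sec:routes}

\subsection{Tubes}
Let $\sigma\subset M_\R$ be a segment with integral direction. A \emph{tube} over $\sigma$ is a germ along $\sigma\times T^n$ of a symplectic embedding of $M_\R\times T^n$ into $X$. We allow an endpoint $p$ to be \emph{capped} by a part $B$ of a basis of $N$, on which both $p$ and the outward primitive direction of $\sigma$ take the value $-1$. This means that near $p$ we replace $M_\R\times T^n$ by the toric manifold with polyhedron $\{y\mid y(b)\ge-1\text{ for }b\in B\}$. Tubes over a union of segments issuing from one point are defined in the same way.

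A tube is \emph{standard} near $p$ via $g\in G$ if it maps the fiber over each nearby $y$ onto $\pi^{-1}(gy)$. Two such maps with the same $g$ differ by a translation along the fibers. So two tubes which are standard via the same $g$ at a common endpoint, and are otherwise disjoint, can be concatenated.

A tube is \emph{closed} if its ends are capped by single vectors $b$ and $b'$. Let $\xi$ be its direction, with $\xi(b)=1$ and $\xi(b')=-1$. The reflection
\begin{equation}\label{refl}
R(y)=y+y(b'-b)\,\xi
\end{equation}
reverses $\sigma$.

\begin{lem}[cf. \cite{Mc1,ABM,Br2}]\label{deflect}
Consider a closed tube and an interior point $p\in\sigma$ with $p\ne Rp$.
\begin{enumerate}
\item The torus over $p$ is Hamiltonian isotopic to the torus over $Rp$. Its displacement energy is at most the affine distance from $p$ to the nearer end of $\sigma$.
\item Let $\lambda$ be an oriented line through $p$, not parallel to $\xi$. There are arbitrarily small neighborhoods $U$ of the preimage of $\sigma$ with a symplectomorphism $\psi:U\to U$ which is the identity where $\lambda\times T^n$ enters $U$, and covers $R$ where $\lambda\times T^n$ leaves $U$.
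\end{enumerate}
\end{lem}

\begin{proof}
The preimage of $\sigma$ is a coisotropic $S^2\times T^{n-1}$. The area of the reduced sphere is the affine length of $\sigma$. A Hamiltonian on the sphere lifts to $S^2\times T^{n-1}$ and extends to $X$ with the same oscillation, and the flow of the extension covers the given flow. So (1) follows from the corresponding facts for circles on a sphere.

Near $\sigma$, the toric manifold of $\{y(b)\ge-1,\ y(b')\ge-1\}$ is a reduction of $\C^2\times T^*T^{n-1}$ by a circle which acts diagonally on $\C^2$. The exchange of the two coordinates of $\C^2$ covers $R$. It is the time one map of a Hermitian form $H$, which descends to the quotient and Poisson commutes with all the linear functions in $\xi^\perp$. Choose $f\in\xi^\perp$ increasing along $\lambda$, and a function $\chi$ which passes from $0$ to $1$ in a very short interval around $f(p)$. Let $U$ be defined by bounds on the functions in $\xi^\perp$, and let $\psi$ be the time one map of $\chi(f)H$.
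\end{proof}

Next let $J$ be a part of a basis of $N$, let $b_0\in J$, and let $\eta\in M$ equal $-1$ on $J$. We define a piecewise linear homeomorphism by
\begin{equation}\label{tau}
\tau(y)=y+\big(y(b_0)-\min_{b\in J}y(b)\big)\eta .
\end{equation}
On the chamber where $b$ attains the minimum, $\tau^{-1}(y)=y+y(b-b_0)\eta$. Let $Y$ be the toric manifold defined by $y(b)\ge-1$ for $b\in J\cup J'$, where $J'\subset\eta^\perp$ and $J\cup J'$ is part of a basis. Let $Y^\flat$ be defined in the same way by $\{b_0\}\cup J'$.

\begin{lem}\label{bend}
For any $A,\epsilon>0$ there is a symplectic embedding
$$
\{1+y(b_0)<A\}\subset Y^\flat\ \longrightarrow\ \{1+\min_{b\in J}y(b)<A+\epsilon\}\subset Y
$$
which preserves the functions in $\eta^\perp$. It covers $\tau^{-1}$ outside the $\epsilon$-neighborhood of the set where the minimum in \eqref{tau} is attained twice.
\end{lem}

We prove this in the appendix. We use it as follows. Suppose we have a tube over a segment $\phi$ with direction $\eta$, capped by $J$. Suppose some other segments leave points of $\phi$ into open chambers of $\tau$. In a thin neighborhood of $\phi$ we replace the tori over these segments by the images, under Lemma \ref{bend}, of the tori over their $\tau$-images. For small $\epsilon$ nothing changes near the boundary of the neighborhood. We obtain tubes over the $\tau$-images, with no new intersections. We call this \emph{bending along $\phi$}.

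\subsection{Routes}
The following definition is recursive, and the depth of the recursion is required to be finite.

\begin{defn}\label{route}
A \emph{route} is a sequence $\sigma_0,\dots,\sigma_k$ of oriented segments in $P$ with integral directions, together with a junction between each two consecutive segments. A junction provides an element $g\in G$ which carries the final point $y\in\Int P$ and the direction of one segment to the initial point and the direction of the next. The \emph{holonomy} is the product of these elements. Pulling back by the partial products develops the route into one straight segment. There are two kinds of junctions.
\begin{enumerate}
\item[(M)] A \emph{mirror} from $y$ to $gy\ne y$. This is a closed route which has $y$ and $gy$ as interior points of its segments, such that its reflection \eqref{refl}, read from the first of these segments to the second, is $g$.
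\item[(C)] A \emph{crossing}. Here we are given $J\subset B(y)$ with $\#J\ge2$, and $\eta\in M$ equal to $-1$ on $J$. The incoming direction attains its maximum on $J$ only at $b_0$, and its minimum only at $b$. The segment $\{y+s\eta\mid 0\le s\le h(y)\}$, called the \emph{finger}, meets only facets with normals in $J$. We put $g(z)=z+z(b-b_0)\eta$.
\end{enumerate}
The segments $\sigma_i$ meet $\partial P$ only at \emph{capped} ends of the route. The final point $y\in\partial P$ is capped by $B$ if the last direction equals $-1$ on $B$ and one of the following holds.
\begin{itemize}
\item $B=B(y)$.
\item There are $J,b_0,\eta$ as in (C), with the point $y$ as finger, such that $\eta=0$ on $B(y)\setminus J$ and $B=\{b_0\}\cup(B(y)\setminus J)$. This finger may also lie on the facets of $B(y)\setminus J$.
\end{itemize}
We always pull $B$ back to the first segment by the holonomy. The initial point is treated symmetrically. A route is \emph{closed} if both ends are capped by single vectors.

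The \emph{support} of a route is the graph formed by its segments, its fingers and the supports of its mirrors. We require the segments of the support to be disjoint except at the junctions which attach them to one another. There is one exception: a finger may contain another finger with the same $J$ and $\eta$.
\end{defn}

When we say that a route meets or avoids a set, we refer to its support.

\begin{lem}\label{realize}
A route gives a tube over its development, with the same caps and with image in any prescribed neighborhood of the preimage of its support. The tube is standard outside arbitrarily short intervals around the junctions and the capped ends. Over such an interval, it stays near the points in question and the mirror or finger attached there.
\end{lem}

\begin{proof}
We use induction on the depth. First realize the mirrors by disjoint closed tubes. They meet the tori over the $\sigma_i$ only at the junctions, where they are standard. By disjointness, the adjacent $\sigma_i$ are not parallel to them. So we can apply Lemma \ref{deflect} (2) at each mirror. Then bend along each maximal finger. The images under $\tau$ of the two segments at a crossing form a straight segment. At a capped end of the second kind, the image of the last segment ends on the face of $Y^\flat$ given by $B$. All these changes take place in disjoint neighborhoods.
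\end{proof}

\section{Existence of routes}\label{sec:exist}

A \emph{ray} is a pair $(y,\xi)$, with $y\in\Int P\setminus\{0\}$ and $\xi\in M$ not parallel to $y$, such that $\xi=-1$ on the set $B=B(y+s\xi)$ for small $s>0$. Its level is $\#B$. A \emph{cap} of the ray is a route which starts at $y$ in the direction $\xi$ and is capped by $B$. Its development has affine length $h(y)$.

\begin{prop}\label{cap}
Let $(y,\xi)$ be a ray of level one on an irrational line. Let $Z$ be a graph containing no initial segment of the ray. Then the ray has a cap which meets $Z$ at most in $y$.
\end{prop}

\begin{prop}\label{mirror}
Let $y\in\Int P$ be irrational, and let $g$ be a placement of $(y,B(y))$ with $gy\ne y$. For any graph $Z$ there is a mirror from $y$ to $gy$ which induces $g$ and meets $Z$ at most in $y$ and $gy$.
\end{prop}

\begin{prop}\label{ratcap}
Consider at most $n+1$ distinct rays, each of level one or two, which start at the same height $h_0$. Let $Z\subset\{h\ge h_0\}$ be a graph. Then the rays have caps which meet each other and $Z$ at most in their initial points.

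Suppose moreover that the first ray $(y,\xi)$ has $B=\{b\}$, that $0<s<h_0$, and that $g$ is a placement of $(y+s\xi,\{b\})$. Then we may require that its cap passes through $g(y+s\xi)$ at the parameter $s$, in the interior of a segment.
\end{prop}

\section{Displacement of the fibers}\label{sec:main}

In this section we assume Propositions \ref{cap}--\ref{ratcap}.

\begin{exm}
Let $u=\delta w$, where $w$ is a vertex and $0<\delta<1$. Let $w'$ be an adjacent vertex. Beyond each of its ends, the segment from $\delta w$ to $\delta w'$ continues as a ray of level one. By Proposition \ref{ratcap} it is part of a closed route, on which $u$ is not the midpoint. So $L(u)$ is displaceable. This covers the six dimensional example of \cite{Mc2}.
\end{exm}

\begin{proof}[Proof of Theorem \ref{main}]
We have to show $e(L(u))\le h(u)$.

If $n\le3$, then $P$ satisfies the star Ewald condition \cite{Mc1}. This gives $\xi\in M$ such that $|\xi(v_i)|\le1$ for all $i$, and such that $\xi$ equals $1$ on one element of $B(u)$ and $0$ on the others. The probe through $u$ in the direction $\xi$ starts at distance $h(u)$ from $u$ and is longer than $2h(u)$. This gives the bound.

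Let $n\ge4$. By Lemma \ref{deflect} (1), it suffices to find a closed tube of length greater than $2h(u)$ which contains $L(u)$ at distance $h(u)$ from one end.

If $u$ is irrational, Lemma \ref{frames} gives a placement $g$ of $(u,B(u))$ with $gu\ne u$. We use the mirror of Proposition \ref{mirror} and Lemma \ref{realize}. The mirror constructed in the proof of that proposition is capped at one end by an element of $B(u)$, and $u$ lies before its midpoint.

Now let $u=\delta x$ be rational, where $x\in\partial P$ and $\delta=1-h(u)$. Then $x\in M_\Q$. Let $B(u)=\{v_1,\dots,v_k\}$.

\smallskip\noindent
\emph{Step 1.} We find $\xi\in M$ with $\xi(v_1)=1$ and a rational marked point $(y,A\cup\{b\})$ such that
\begin{equation}\label{corner}
y\in u+\R_{>0}\,\xi,\qquad \xi(b)=-1,\qquad \xi\ge0\text{ on }A,\qquad A\neq\emptyset .
\end{equation}
Its height will be at least $h(u)$.

Suppose $k\ge2$. Let $w$ be a vertex of the smallest face containing $x$. Let $Q$ be the least positive integer with $a=Q(x-w)/\nu\in M$. Put
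$$
\xi=\e_1-a,\qquad y=u+\frac{\delta\nu}{Q}\xi=\delta\Big(w+\frac\nu Q\e_1\Big),\qquad A=\{v_2,\dots,v_k\}.
$$
Edges have length at least $\nu$. So $B(\cdot)=A$ on the open segment from $u$ to $y$, and $h$ is constant there. The point $y$ vanishes on $Q(v_1-v_2)+\nu v_2\in N_0$, on which $\xi=Q$. It also vanishes on $v_j-v_2$ for the normals $v_j\notin B(u)$ at $w$, on which $\xi=-a(v_j)$. These values of $\xi$ are coprime by the minimality of $Q$. Hence there is $\gamma\in N_0$ with $y(\gamma)=0$ and $\xi(\gamma)=-1$. Put $b=v_2+\gamma$. The set $A\cup\{b\}$ is part of a basis, because $\xi$ vanishes on $A$ and $\xi(b)=-1$.

Suppose $k=1$. Write $x(N_0)=c\Z$ with $c>0$. We claim that $c<2$. Otherwise $x(v_j)\ge1$ for all $j\ne1$, since $x(v_j-v_1)$ is a positive multiple of $c$. The vector $-v_1$ is a nonnegative integral combination of the other normals. Pairing with $x$ shows that it is itself a normal. For any point $z$ of the corresponding facet, $x+z$ is nonnegative on all normals, so $z=-x$. This is absurd, and the claim follows.

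The operations in the proof of Lemma \ref{frames} give a frame of $(u,\{v_1\})$ containing a vector $b$ of gap $\delta c$. Choose $\xi$ with $\xi(v_1)=1$ and $\xi(b)=-1$. Put $y=u+(\delta c/2)\xi$ and $A=\{v_1\}$. The height of this marked point is $1-\delta(1-c/2)<1$.

\smallskip\noindent
\emph{Step 2.} Take a frame of $(y,A\cup\{b\})$ as in Lemma \ref{frames} (2). By adding multiples of $b-b'$, with $b'\in A$, we arrange $\xi\le-2$ on its vectors of gap zero outside $A\cup\{b\}$. Let $g$ put this frame at a vertex. If $k\ge2$ we choose the vertex so that $z=gy$ does not lie on $[u,y]$. This is possible, since $\delta^{-1}[u,y]$ meets the $1$-skeleton of $P$ within two edges at $w$.

We now number the normals at this vertex so that $\bar v_1$ corresponds to $b$, and $\bar v_2,\dots,\bar v_p$ correspond to the other vectors of gap zero outside $A$. Thus $p\le n-1$. Let $\bar\e_j$ be the dual basis. For $2\le j\le p$, let $\tau_j$ be the map \eqref{tau} for
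$$
J=\{\bar v_1,\bar v_j\},\qquad b_0=\bar v_1,\qquad \eta_j=-\bar\e_1-\bar\e_j .
$$
On a vector with coordinates $\zeta_j<\zeta_1$, the map $\tau_j^{-1}$ acts by $(\zeta_1,\zeta_j)\mapsto(2\zeta_1-\zeta_j,\zeta_1)$ and fixes the other coordinates. Put
$$
\zeta=\tau_p^{-1}\cdots\tau_2^{-1}(g\xi).
$$
The inequality $\zeta_j<\zeta_1$ holds at each stage. After the first stage the first two coordinates are $(\ge0,-1)$, and each later stage makes one more coordinate nonnegative. So $\zeta$ equals $-1$ on exactly one element of $B(z)$ and is nonnegative on the others. This is also true if $p=1$. Thus $(z,\zeta)$ is a ray of level one, and each $(z,\eta_j)$ is a ray of level two.

\smallskip\noindent
\emph{Step 3.} We apply Proposition \ref{ratcap} to these $p$ rays and one more.

If $k=1$, the extra ray is $(z,-g\xi)$. We require its cap to pass through $u$, using the placement $g^{-1}$.

If $k\ge2$, the extra ray is $(u,-\xi)$. We take $Z=[u,y']\cup g[y',y]$, where $y'\in[u,y]$ is irrational and close to $y$. Then $g$ is a placement of $(y',A)$, and we join $y'$ to $gy'$ by Proposition \ref{mirror}.

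In both cases we obtain capped routes which leave $z$ in the directions $-g\xi,\zeta,\eta_2,\dots,\eta_p$ and are otherwise disjoint. The first one contains $u$ at distance $h(u)$ from its cap. By Lemma \ref{realize} they give a tube over a star with center $z$.

We bend along the arms $\eta_p,\dots,\eta_2$ in this order, discarding each arm after use. The directions $-g\xi$ and $\eta_i$, $i\ne j$, are positive on $\bar v_j-\bar v_1$. So they lie in the open chamber fixed by $\tau_j$. The arm $\zeta$ lies in the other open chamber at each stage, and it ends with the direction $g\xi$. The two remaining arms therefore form a closed tube. The torus $L(u)$ lies strictly before $z$, and the part after $z$ has length $h(z)\ge h(u)$. This is the required tube.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classify}]
Sufficiency follows from Proposition \ref{mirror} and Lemmas \ref{realize} and \ref{deflect} (1).

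Conversely, let a Hamiltonian diffeomorphism carry $L(u)$ to $L(u')$. Define $g$ so that $(g^*)^{-1}$ is the induced map on $H_1=N$. For $\beta\in\pi_2(X,L(u))$ with Maslov index $\mu(\beta)$ we have
$$
\omega(\beta)-\mu(\beta)/2=u(\partial\beta),\qquad \mu(\beta)/2\equiv-w(\partial\beta)\bmod\nu,
$$
as one checks on the discs dual to the facets. Hence $gu=u'$ and $g\in G$. For small $y$, the image of $L(u+y)$ is Hamiltonian isotopic to $L(u'+gy)$. So $h(u+y)=h(u'+gy)$ by Theorem \ref{main}, and this implies $g^*B(u')=B(u)$.
\end{proof}

\section{Change of placement near a wall}\label{sec:wall}

We prove Proposition \ref{cap} by induction on the height. Fix $t<t_1<1$. For a vertex $w$ put
$$
O_w=\{y\in\Int P\mid h(y)<t_1,\ \ell_j(y)>h(y)+\rho\text{ for all facets $j$ not through $w$}\}.
$$
By compactness of $\partial P$ we can fix $\rho>0$ with two properties. The $O_w$ cover $\{0<h<t_1\}$. Also, at these heights, $O_w$ contains the cone over the half nearest $w$ of each edge at $w$.

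Choose $\eps\in(0,t_1-t)$ as follows. If $y\in O_w$ and $\xi$ takes values in $[-1,3\nu]$ on the normals at $w$, then $B(y+s\xi)$ consists of normals at $w$ for $0\le s\le\eps$. If in addition $(y,\xi)$ is a ray of level one, we call the segment
$$
\{y+s\xi\mid 0\le s\le\min(\eps,h(y))\}
$$
a \emph{descent}. It has level one for $s>0$, since no gap at $w$ decreases along it.

\emph{In this section and the next we assume that Proposition \ref{cap} holds for rays starting at height at most $t_0$, where $0\le t_0\le t$. The points considered have height in $(0,t_0+\eps)$.} The assumption is vacuous for $t_0=0$. It implies that a descent on an irrational line either is already a cap or can be completed to a cap, and that the added part can be made to avoid any other graph missing the end of the descent.

Let $x(s)=x+s\xi$ be an irrational line, and let $b\in N_1$ satisfy $\xi(b)=\pm1$. We regard $(x(s),\{b\})$ as a marked point. Its height is strictly monotone in $s$.

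\begin{defn}
A \emph{hit} is a pair $(s_0,\gamma)$ such that $\gamma\in N_0$, the set $\{b,\gamma\}$ is part of a basis, and
$$
x(s_0)(\gamma)=0,\qquad \xi(\gamma)<0,\qquad \xi(\gamma)\ne-2 .
$$
An \emph{incoming placement} is a placement of $(x(s_0),\{b,b+\gamma\})$. An \emph{outgoing placement} is a placement of $(x(s_0),\{b,b-\gamma\})$.
\end{defn}

An incoming placement is a placement of $(x(s),\{b\})$ for $s$ slightly less than $s_0$. An outgoing placement is one for $s$ slightly greater than $s_0$.

\begin{lem}\label{wall}
Let $g,g'$ be incoming placements of a hit $(s_0,\gamma)$, and let $Z$ be a graph. Assume that, near $gx(s_0)$ and $g'x(s_0)$, every point of $Z$ which has level one and has the height of some $x(s)$ with $s<s_0$ lies on one of the lines $gx(\cdot)$, $g'x(\cdot)$.

Then there are $s'<s''<s_0$, arbitrarily close to $s_0$, and a route from $gx(s')$ to $g'x(s'')$ with initial direction $g\xi$ and holonomy $g'g^{-1}$. It meets $Z$ only within $gx([s',s''])\cup g'x([s',s''])$.
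\end{lem}

Reversing $s$ gives the same statement for outgoing placements.

\begin{proof}
Let $s<s_0$ be close to $s_0$, and put $d=x(s)(\gamma)>0$. In this proof, \emph{bounded} means bounded as $d\to0$. We call a placement $f$ of $(x(s),\{b\})$ a \emph{position}.

Suppose $fx(s)\in O_w$ and $f^*v_i=b$. A \emph{pivot} is another normal $v_j$ at $w$ whose gap at $fx(s)$ is $O(d)$ and which satisfies
\begin{equation}\label{transv}
(f\xi)(v_i+v_j)\ne0 .
\end{equation}
We consider two moves, which compose $f$ with the maps
$$
y\mapsto y+K\,y(v_j-v_i)\,\e_l\quad(K\in\Z,\ l\ne i,j),\qquad
y\mapsto y+y(v_j-v_i)(\e_i-\e_j).
$$
We call them a \emph{shear} and a \emph{swap}. We require the result to be a position. We also require the segment from the old point to the new one to lie in a compact subset of $O_w$ which is independent of $d$.

\smallskip\noindent
\emph{Step 1: a bounded number of moves carries $g$ to $g'$.}
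The normal corresponding to $b+\gamma$ is a pivot, since $\xi(2b+\gamma)\ne0$. Let $v_i,v_j$ be the normals corresponding to $b,b+\gamma$ under $g$. The points of the height of $x(s_0)$ with $B(\cdot)=\{v_i,v_j\}$ form a connected set, which is covered by the $O_w$. So we can join $gx(s_0)$ to a multiple $rw$ of a vertex by a polygonal path in the closure of this set, each of whose sides lies in some $O_{w'}$ and is parallel to an edge at $w'$. Shears with pivot $b+\gamma$ follow this path to within $O(d)$. They lead to a position which puts at a vertex a frame
$$
(b,\ b+\gamma,\ b+\gamma_3,\dots,b+\gamma_n),\qquad 0<x(s)(\gamma_l)\le2d,\quad \xi(2b+\gamma_l)\ne0 .
$$
We call such a position \emph{reduced}. Any class of $\gamma_l$ modulo $\gamma$ has two representatives which satisfy the first condition, and at least one of them satisfies the second. Reduced positions which agree modulo $\gamma$ differ by shears. We treat $g'$ in the same way. It remains to connect two reduced positions whose frames are fixed modulo $\gamma$.

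At a reduced position every normal other than $v_i$ is a pivot. Swaps therefore give all bijections between the frame and the normals. Shears give $\gamma_l\mapsto\gamma_l+\gamma_j$, after which we reduce again, and all moves are reversible. So we can apply any element of $GL_{n-2}(\Z)$ to the $\gamma_l$ modulo $\gamma$. Up to these changes, the frame modulo $\gamma$ is determined by the vector $f^{-1}w$, on which it takes the value $-1$. The possible vectors form one coset of $\nu\Lambda$, where $\Lambda=M\cap b^\perp\cap\gamma^\perp$.

Two shears carry us along an edge $\e_l$ of length $L$ to the adjacent vertex. They add $Lf^{-1}\e_l$ to $f^{-1}w$. By the preceding paragraph, the edge can be any edge at $w$, and $f^{-1}\e_l$ can be any primitive vector of $\Lambda$. Going out and back, we add $L$ times any sum of two primitive vectors. Such sums generate $\Lambda$, which has rank $n-2\ge2$. Since the edge lengths generate $\nu\Z$, the claim follows. The number of moves does not depend on $d$.

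We record a property of the positions $f$ in this chain. The point $fx(s_0)$ is independent of $d$, while $fx(s)$ tends to a limit as $d\to0$. If these two points differ, then $f\xi\to\infty$, so $f\xi$ is not the direction of any segment of $Z$ for small $d$. If they agree, the limit is irrational. It then lies on the first or the last polygonal path, and equals $gx(s_0)$ or $g'x(s_0)$. In both cases:
\begin{equation}\label{notinZ}
\text{near $fx(s)$, no segment of $fx(\cdot)$ lies in $Z$, unless $fx(\cdot)$ is $gx(\cdot)$ or $g'x(\cdot)$.}
\end{equation}

\smallskip\noindent
\emph{Step 2: a family of mirrors.}
Let $i,j,l,m$ be four distinct indices at $w$. Put
$$
\xi_K=\e_i-\e_j+K\e_l+\e_m,\qquad R_K(y)=y+y(v_j-v_i)\,\xi_K .
$$
For every $K$, the shear with coefficient $K_0$ equals $R_{K-K_0}R_K$. The swap is $R_K$, followed by a shear which undoes $K\e_l$ and a shear which undoes $\e_m$. We add the position before this last shear to the chain of Step 1. It is independent of $K$ and satisfies \eqref{notinZ} for the same reason.

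We construct a mirror for $R_K$. Let $y$ and $y'=R_Ky$ be points of level one with $B(y)=\{v_i\}$ and $B(y')=\{v_j\}$. Let $d'=y(v_j-v_i)=O(d)$, and let $z$ be the midpoint of $[y,y']$. Consider the half lines
$$
z+t\big(\pm(\e_i-\e_j)+\kappa\e_l-\e_m\big),\qquad t>0,\ \kappa\in\Z .
$$
The prolongation of $[y',y]$ beyond $y$ is the one with the minus sign and $\kappa=-K$, for $t>d'/2$.

Take two such half lines with opposite signs and with values of $\kappa$ differing by $2$. Their points with the same $t$ are joined by a segment with direction $\e_i-\e_j\pm\e_l$. Prolong this segment at both ends by descents. Once these are completed to caps, we have a mirror which carries one half line to the other. We call it a \emph{small mirror}.

We use small mirrors, at increasing values of $t$ very close to $d'/2$, to decrease $|\kappa|$ until $|\kappa|\le1$. Then we continue by a descent. The junction points lie within $O(d)$ of $[y,y']$, hence in $O_w$. They have level one, because $\ell_l$ stays between its values at $y$ and $z$, up to an arbitrarily small error. We treat the prolongation beyond $y'$ in the same way, with $+\e_m$ in place of $-\e_m$.

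Before the descents are completed, all these segments lie in the hyperplane
$$
H=\{\ell_i+\ell_j=\ell_i(y)+\ell_j(y)\}.
$$
They are disjoint as Definition \ref{route} requires, since $\ell_m$ is strictly monotone along the route through $y$ and $y'$, and constant along each small mirror.

We call $[y,y']$, and the two segments from $z$ to the ends of the final descents, the \emph{main segments}. All the other segments lie where $\ell_m$ is arbitrarily close to, but different from, $\ell_m(y)$ or $\ell_m(y')$.

Now fix $y$ and vary $K$. The segments $[y,y']$ meet only in $y$. The other main segments have at most $12$ possible directions, none parallel to $\e_l$, and their initial point $z$ moves parallel to $\e_l$. Hence:
\begin{equation}\label{count}
\text{a point other than $y$ lies on a main segment for at most $13$ values of $K$.}
\end{equation}

\smallskip\noindent
\emph{Step 3: disjointness.}
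We now have a bounded sequence of operations. Each is either a single $R_K$, or a product $R_{K-K_0}R_K$ which leads to a prescribed position of the chain. In each of them we let $K$ range over the first $A$ integers greater than $\max(K_0,0)+1$, with $K_0=0$ for a single $R_K$. Here $A$ is a constant independent of $d$, chosen below. For small $d$, all the intermediate points have level one and lie in $O_w$. We fix such a $d$.

We perform the reflections at parameters $s<s_1<s_2<\cdots$. Each is chosen generic and sufficiently close to its predecessor, for all of the finitely many choices of the $K$. The segments of our route between successive reflections are disjoint, since the height is monotone. The hyperplane $H$ of the reflection at $s_a$ does not depend on $K$. By \eqref{transv} it moves with $s_a$. So by genericity it contains no segment of $Z$, no segment of our route, and no segment belonging to another reflection.

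We choose the $K$ successively, adding to $Z$ the main segments and the segments of the route already chosen. The one or two hyperplanes of the next operation meet this graph in a bounded number of points, and the bound does not depend on $A$. We apply \eqref{count} at the initial point of the operation, and for a product also at its prescribed final point. If $A$ is large, some $K$ gives main segments which meet the graph at most in these points.

The segment of the route which leaves a reflection starts outside the graph, unless it runs along $gx(\cdot)$ or $g'x(\cdot)$. At a point depending on $K$ this is part of the choice of $K$. At a prescribed position it follows from \eqref{notinZ} and genericity. The segment then stays outside, because the next parameter is close.

Next we insert the small mirrors, one reflection at a time. The hyperplane $H$ meets all the rest in finitely many points. We use generic values of $t$ so close to $d'/2$ that the levels of $\ell_m$ involved contain none of these points.

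By genericity and the last remark of Section \ref{sec:frames}, all the descents lie on irrational lines. We complete them one after another by the inductive assumption, avoiding everything constructed before.
\end{proof}

\section{Induction on the height}\label{sec:induction}

We keep the assumption and the notation of Section \ref{sec:wall}.

\begin{lem}\label{dense}
The parameters of the hits with $\xi(\gamma)=-3\nu$ are dense. If $\xi(b)=-1$, each such hit has an outgoing placement $f$ such that $fx(\cdot)$ begins with a descent which avoids a given graph.
\end{lem}

\begin{proof}
The lattice $\xi^\perp\cap N$ is complementary to $b$, and $x$ takes two independent values on it. So it has a basis on which $x$ is arbitrarily small. A change of basis from a fixed finite set moves all but one of the basis vectors into $N_0$. Since $n-2\ge2$, we obtain basis vectors $\beta_1,\beta_2\in N_0$ with $x(\beta_1)$ small and nonzero. The classes $\gamma=\beta_2+K\beta_1-3\nu\xi(b)b$ give hits whose parameters form a progression of step $|x(\beta_1)|/3\nu$.

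For the second assertion apply Lemma \ref{frames} (1) to $(x(s_0),\{b,b-\gamma\})$. Adding multiples of $\gamma$ to the other vectors of the frame does not change their gaps, and brings the values of $\xi$ on them into $[-1,3\nu]$. Only finitely many directions $f\xi$ then occur. So the descent can be made to avoid the graph.
\end{proof}

\begin{lem}\label{steer}
Let $(s,\gamma)$ and $(s',\gamma')$ be hits with $s<s'$. Let $g$ be an incoming placement of the first and $g'$ an outgoing placement of the second. Let $Z$ be a graph which near $gx(s)$ consists of the incoming segment, and near $g'x(s')$ consists of the outgoing segment. After an arbitrarily small shortening, these two segments can be joined by a route with holonomy $g'g^{-1}$ which avoids the rest of $Z$.
\end{lem}

\begin{proof}
Call $\max(|x(s)(\gamma')|,|x(s')(\gamma)|)$ the \emph{distance} between two hits. By Lemma \ref{dense} we can insert finitely many hits so that successive distances are less than any given $\alpha$.

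We may assume, after doubling $\alpha$, that $\{b,\gamma,\gamma'\}$ is part of a basis for any two successive hits. Indeed, since $n\ge4$, some primitive $\varphi\in M$ vanishes on $b,\gamma,\gamma'$. Take $\beta\in N_0$ with $\varphi(\beta)=1$, and put $\gamma''=\beta+K\gamma+K'\gamma'$. Choose $K'$ so that $x(s)(\gamma'')\in(0,\alpha]$, and $K$ so that $x(s')(\gamma'')\in[-2\alpha,0)$. There are at least two choices of $K$, so we can arrange $\xi(\gamma'')\ne-2$. We insert this hit.

Let $v_1,v_2,v_3$ be normals at a vertex $w$, and put $S=\{\ell_1=\ell_2=\ell_3\}$. The segments of $Z$ not contained in $S$ meet it in finitely many points. So there is a point $z$ in the relative interior of the face $\{\ell_1=\ell_2=\ell_3=0\}$ such that these segments miss a neighborhood $V$ of the part of $\R_{>0}z$ at the heights under consideration.

For successive hits, put a frame $(b,b-\gamma,b+\gamma',b_4,\dots,b_n)$ at $w$ by an element $f$. Adding $\gamma'$ to $b_l$ changes its gap at $s$ but not at $s'$. Adding $\gamma$ does the opposite. So we can bring both $fx(s)$ and $fx(s')$ within $O(\alpha)$ of $\R_{>0}z$. For small $\alpha$, the segment $fx([s,s'])$ lies in $V\setminus S$, and so it avoids $Z$. The element $f$ is an outgoing placement of the first hit and an incoming placement of the second. The segments so obtained are pairwise disjoint.

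At each hit, including the first and the last, we also construct a crossing. Lemma \ref{frames} (1) gives an incoming placement $f$ near the vertex $w$, with $f^*v_i=b$ and $f^*v_j=b+\gamma$, such that the finger in the direction $\eta=w$ avoids everything constructed so far. The crossing map is $y\mapsto y+y(v_j-v_i)w$. Its transpose sends $v_j$ to $v_i$ and $v_i$ to $2v_i-v_j$. So its composite with $f$ is an outgoing placement. We attach short incoming and outgoing segments to the crossing. Finally we apply Lemma \ref{wall} just before and just after each hit.
\end{proof}

Combining Lemmas \ref{dense} and \ref{steer} with the inductive assumption, we obtain:

\begin{cor}\label{caphit}
Let $\xi(b)=-1$, and let $Z$ be a graph which near the point of an incoming placement of a hit consists of the incoming segment. After an arbitrarily small shortening, this segment can be continued to a cap which avoids the rest of $Z$.
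\end{cor}

\begin{lem}\label{levelone}
Proposition \ref{mirror} holds for points $y$ of level one and height less than $t_0+\eps$.
\end{lem}

\begin{proof}
Let $B(y)=\{b\}$. By Lemma \ref{frames} (1), some frame contains a vector $b'$ of very small gap $d>0$. Put
$$
\Xi=\{\xi\in M\mid \xi(b)=1,\ \xi(b')=-1\}.
$$
Its linear span $(b+b')^\perp$ has dimension at least $3$ and does not contain $y$. For $\xi\in\Xi$ put $x(s)=y+s\xi$. Let $\sigma$ and $\sigma'$ be the closures of the maximal segments of level one around $s=0$ on the lines $x(\cdot)$ and $gx(\cdot)$. If $\xi$ is large, then $|s|=O(1/|\xi|)$ on them.

We choose a large $\xi$ with the following properties.
\begin{enumerate}
\item The line $x(\cdot)$ is irrational, and $\sigma\cup\sigma'$ meets $Z$ at most in $y$ and $gy$.
\item The ends of $\sigma$ and $\sigma'$ have level two.
\item $\sigma$ and $\sigma'$ are disjoint.
\end{enumerate}
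Condition (1) excludes finitely many subspaces of dimension at most $2$. The points of level at least three lie in finitely many subspaces of codimension two. So (2) excludes finitely many proper subspaces containing $y$. None of these subspaces contains $\Xi$.

For (3), a common point would have the same height, and hence the same parameter $s$, on both segments. Choose a linear function $\varphi$ with $\varphi(gy-y)\ne0$. Then (3) holds if $|\varphi(g\xi-\xi)|/|\xi|$ is small. This is true for the large $\xi$ in an open cone of the affine lattice $\Xi$, which has rank at least two. Such a cone is not covered by the excluded subspaces. So $\xi$ exists.

Let $R$ be the reflection \eqref{refl}. It fixes $z=x(d/2)$, and $(z,\{b,b'\})$ is an irrational marked point. Choose a placement $f$ of it with $fz\notin Z\cup\sigma\cup\sigma'$, and write $B(fz)=\{v_i,v_j\}$. For $\zeta\in M\cap v_i^\perp\cap v_j^\perp$ we may compose $f$ with $p\mapsto p+p(v_j-v_i)\zeta$. This fixes $fz$ and changes $f\xi$ by $\pm2\zeta$. Let $\sigma''$ be the closure of the maximal segment of $fx(\cdot)$ around $fz$ on which $B(\cdot)\subset\{v_i,v_j\}$. As before, a large generic $\zeta$ makes $\sigma''$ disjoint from $Z\cup\sigma\cup\sigma'$, with ends of level two at parameters close to $d/2$.

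At each of the six ends of $\sigma,\sigma',\sigma''$, a gap of fixed size has closed in a very short time. So its slope exceeds $2$ in absolute value, and the end is a placed hit. The two halves of $\sigma''$ are $fx(s)$ and $fRx(s)$ for $s\le d/2$. By Lemma \ref{steer} we join the upper end of $\sigma$ to the first half, and the upper end of $\sigma'$ to the second. We cap the lower ends of $\sigma$ and $\sigma'$ by Corollary \ref{caphit}.

The result is a closed route with caps $b$ and $b'$. Its holonomy from $\sigma$ to $\sigma'$ is $gR$. So it is a mirror inducing $gR\circ R=g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cap}]
Consider a ray $x(s)=y+s\xi$ with $h(y)\le t_0+\eps/2$. Choose a small $s_1>0$ such that $x((0,s_1])$ has level one and avoids $Z$. By Lemma \ref{dense} there is a hit with parameter in $(0,s_1)$, and a descent on a line $fx(\cdot)$ which starts at this hit and avoids $Z\cup x([0,s_1])$. It contains $fx(s_1)$. We join $x(s_1)$ to $fx(s_1)$ by Lemma \ref{levelone}, and we complete the descent.

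Thus the inductive assumption passes from $t_0$ to $t_0+\eps/2$. Since $\eps$ does not depend on $t_0$, we reach $t$ in finitely many steps. Since $t<1$ was arbitrary, Proposition \ref{cap} and Lemma \ref{levelone} hold at all heights.
\end{proof}

\section{Higher levels and rational rays}\label{sec:higher}

\begin{proof}[Proof of Proposition \ref{mirror}]
We use induction on the level $q$ of $y$. We have $q\le n-1$, since points of level $n$ are rational. The case $q=1$ is Lemma \ref{levelone}.

Let $q\ge2$ and $B(y)=\{b_1,\dots,b_q\}$. There are infinitely many $\xi\in M$ with $\xi(b_1)=1$ and $\xi(b_i)=0$ for $i\ge2$. Since $y(b_2)\ne0$, a $2$-dimensional subspace containing $y$ contains at most one of them. So we can choose $\xi$ such that $x(s)=y+s\xi$ is irrational, and such that neither $\xi$ nor $g\xi$ is parallel to a segment of $Z$.

Choose $\beta\in\xi^\perp\cap N_0$ with $d=y(\beta)$ positive and small, and put $b'=2b_2-b_1+\beta$. Then $b'\in N_1$ has gap $d$, and $\xi(b')=-1$. Let $R\in G$ be the reflection \eqref{refl} for $b_1$ and $b'$. It fixes $z=x(d/2)$, and $R^*$ fixes $b_2,\dots,b_q$.

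For small $d$, the segments $x([-d,d/2])$ and $gx([-d,d/2])$ are disjoint and meet $Z$ at most in $y$ and $gy$. We have $B(z)=\{b_2,\dots,b_q\}$, and $gR$ is a placement of $(z,B(z))$. By induction we join $z$ to $gz$ by a mirror inducing $gR$. At their other ends the two segments continue as rays of level one, which we cap by Proposition \ref{cap}. We obtain a closed route with caps $b_1$ and $b'$. It is a mirror inducing $g$, as in Lemma \ref{levelone}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ratcap}]
\emph{Step 1: a separate region for each ray.}
The $1$-skeleton of $P$ is a regular graph of degree $n\ge4$ with at least $n+1$ vertices. Orient it so that the numbers of incoming and outgoing edges at each vertex differ by at most one. Then at least two edges leave each vertex. So we can assign to each ray its own vertex $w$ and two edges $[w,w']$, $[w,w'']$, with directions $\e,\e'$, so that no edge is used twice.

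Put $\eta=w$ if the ray has level one, and $\eta=w+\e'$ if it has level two. Consider the compact set
$$
E=\{r(w+c\e)+s\eta\mid 1-h_0\le r\le1,\ 0\le s\le1-r,\ 0\le c\le\nu/2\}.
$$
It lies in the cone over the triangle $ww'w''$ with the side $[w',w'']$ removed. These truncated triangles are pairwise disjoint, because two of them in the same $2$-face have nonadjacent apexes. So the sets $E$ of the different rays have disjoint neighborhoods $U$. The points of $E$ have level at least two. Hence we may assume that the closures of the sets $U$ miss the prescribed point in the last assertion.

\smallskip\noindent
\emph{Step 2: local pieces.}
Fix a ray $x(s)=y+s\xi$, with $B=\{b_1\}$ or $B=\{b_1,b_2\}$, and put $q=\#B$. Let $v'$ be the normal at $w$ dual to $\e'$. If $q=2$, we always put $b_2$ on $v'$. For each $s\in(0,h_0]$ we construct a route in $U$ over a short interval of parameters around $s$, which is capped by $B$ if $s=h_0$.

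If $x(s)$ is irrational, we use a placement given by Lemma \ref{frames} (1) at $w$.

If $x(s)$ is rational, take a frame $b_1,\dots,b_n$ with gaps $(0,\dots,0,rc)$ as in Lemma \ref{frames} (2). Let $I$ be the set of $l>q$ such that $b_l$ has gap zero. It contains $q+1$. We can arrange $\xi(b_l-b_1)\ne0$ for some $l\in I$. For $c=0$ this holds because $\xi$ is not parallel to $x(s)$. If $c>0$ and it fails, take $0\ne\beta\in N_0$ in the span of $b_1,b_n$ with $x(s)(\beta)=0$. Then $\xi(\beta)\ne0$ for the same reason, and we add $\beta$ to $b_{q+1}$. A change of basis of the $b_l-b_1$, $l\in I$, now makes all the values of $\xi$ on them negative, with a unique minimum.

Put the frame at $w$ so that $x(s)$ goes to $r(w+c\e)$. Let $J$ consist of the normals corresponding to $b_1$ and to the $b_l$ with $l\in I$. Then $J$ and $\eta$ define a crossing whose finger lies in $E$. If $s=h_0$, they define a capped end of the second kind. If $q=2$ we have $\eta(v')=0$. So for both values of $q$, the segments on the two sides of the crossing are given by placements of $(x(\cdot),B)$.

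If $q=1$, all these pieces have level one away from their crossings, while the fingers have level at least $n-1$. If $q=2$, then $v'\in B(\cdot)$ along every piece, while on a finger this holds only at its initial point. So the pieces meet the fingers only at crossings. The fingers are parallel, and two of them which meet are nested and have the same $J$.

\smallskip\noindent
\emph{Step 3: assembly.}
Follow all the rays down to a common height $h_1$ just below $h_0$, at which their points are irrational. By compactness, finitely many local pieces cover the remaining parameters of each ray. We choose the first piece so that it misses the ends of all the initial segments. If a placement is prescribed, we take $h_1$ above it and use it on a short interval.

We cut the pieces so that successive ones share a single parameter, at which $x(s)$ is irrational. This is possible because $x(s)$ is rational for only countably many $s$. Either the two pieces lie on the same line and we simply continue along it, or we can choose the parameter so that their endpoints differ.

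The pieces of one ray are disjoint because the height is monotone. Those of different rays are disjoint by Step 1. All of them, and their fingers, lie below $h_0$, and so they avoid $Z$. We now supply the junctions one at a time by Proposition \ref{mirror}, avoiding $Z$ and everything constructed before.
\end{proof}

This completes the proofs of Theorems \ref{main} and \ref{classify}.

\section{Appendix: The local model for bending}

\begin{proof}[Proof of Lemma \ref{bend}]
Let $J=\{b_0,\dots,b_p\}$. Complete $J\cup J'$ to a basis of $N$ by vectors in $\eta^\perp$. Then $Y=\C^{p+1}\times Y'$ and $Y^\flat=\C\times T^*T^p\times Y'$, and we may ignore $Y'$.

Let $(a_i,\theta_i)$ be action-angle coordinates on $\C^{p+1}$, with angles in $\R/\Z$. Let $(t,\theta)$ be such coordinates on $\C$, and $(\lambda_i,\varphi_i)$ on $T^*T^p$. Put $m_0(\lambda)=\min(0,\lambda_1,\dots,\lambda_p)$. The map $\tau^{-1}$ is given by $a_0=t-m_0(\lambda)$ and $a_i=a_0+\lambda_i$.

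Let $m$ be the convolution of $m_0$ with an even bump function of small support. Since $m_0$ is concave, we have $m_0-\epsilon/2<m\le m_0$. Also $m=m_0$ outside a small closed neighborhood $V$ of the set where $m_0$ is not smooth. For $t>0$ and $0<\theta<1$ define $\kappa$ by
$$
a_0=t-m(\lambda),\quad a_i=a_0+\lambda_i,\quad
\theta_i=\varphi_i+\theta\frac{\partial m}{\partial\lambda_i},\quad
\theta_0=\theta-\sum_{i\ge1}\theta_i .
$$
A direct calculation gives $\sum da_i\wedge d\theta_i=dt\wedge d\theta+\sum d\lambda_i\wedge d\varphi_i$. Moreover $t\le\min a_i<t+\epsilon/2$. For $\lambda\notin V$ the derivatives of $m$ are locally constant integers. There $\kappa$ extends across the slit $\{\theta=0\}\cup\{t=0\}$, and it covers $\tau^{-1}$. The extended map preserves $\lambda$ and is injective.

Choose a Hamiltonian isotopy supported in the disc $\{t<A+\epsilon/2\}$ which moves the disc $\{t\le A\}$ off the slit. Multiply its Hamiltonian by a function of $\lambda$ which equals $1$ near $V$ and vanishes outside a slightly larger neighborhood. Let $\psi$ be the time one map of the product on $\C\times T^*T^p$. It preserves $\lambda$ and sends $\{t<A\}$ into the domain of $\kappa$. The composite $\kappa\circ\psi$ is the required embedding.
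\end{proof}

\end{document}
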